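# P-points after adding arbitrarily many random reals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borodulin-Nadzieja and Sobota proved that there is a P-measure after adding any number of random reals to a model of CH. We determine whether "P-measure" can be improved to "P-point". If $0^\#$ does not exist, it can: there is even a strong P-point, and CH can be weakened to $\mathfrak d=\mathfrak c$. On the other hand, from large cardinals we construct a model of GCH over which adding $\kappa$ random reals gives a model with a P-point if and only if $\kappa<\aleph_\omega$. In particular, the bound $\aleph_\omega$ in a theorem of Dow and Guzmán is optimal.

## 1. Introduction

For an infinite cardinal $\kappa$, let $\mathbb M_\kappa$ be the measure algebra of $2^\kappa$. Ultrafilters on $\omega$ are nonprincipal. An ultrafilter $\mathcal U$ is a *P-point* if each countable subfamily of $\mathcal U$ has a pseudointersection in $\mathcal U$. It is a *strong P-point* (or *Canjar ultrafilter*) if for every sequence $(\mathcal C_n)$ of nonempty compact subsets of $\mathcal U$ there is an interval partition $(I_n)$ of $\omega$ such that $\bigcup_n(Y_n\cap I_n)\in\mathcal U$ whenever $Y_n\in\mathcal C_n$ for all $n$. Strong P-points are P-points, and P-points are exactly the two-valued P-measures.

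### Previous results

Borodulin-Nadzieja and Sobota [BS] proved that if the ground model has a P-point, then every $\mathbb M_\kappa$ forces that there is a P-measure. This applies in particular under CH.

P. E. Cohen [Co] had claimed the stronger statement

> (C) under CH, every $\mathbb M_\kappa$ forces that there is a P-point,

but his proof has a gap (see the appendix of [CG]). Kunen obtained P-points when $\omega_1$ Cohen reals are added before the random reals (see [DG]). Dow [Do] proved (C) for $\kappa=\omega_2$ assuming $\square_{\omega_1}$. The best result I know is due to Dow and Guzmán [DG]: **under CH, $\mathbb M_\kappa$ forces that there is a strong P-point whenever $\kappa<\aleph_\omega$.**

In the negative direction, Borodulin-Nadzieja, Cancino-Manríquez and Morawski [BCM] found a random extension with a P-measure and no P-point. Their ground model is a "unique P-point" model, in which CH fails.

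### New results

For a singular cardinal $\mu$ of cofinality $\omega$, let $(\mathrm A_\mu)$ be the conjunction of the following two statements.

1. There are countable sets $s_\xi\subseteq\mu$, for $\xi<\mu^+$, such that every countable subset of $\mu$ is contained in some $s_\xi$.
2. There are countable sets $w_\eta\subseteq\mu^+$, for $\eta<\mu^+$, and a club $E\subseteq\mu^+$ with the following property. Every $\delta\in E$ of cofinality $\omega_1$ has a cofinal subset of order type $\omega_1$ all of whose proper initial segments belong to $\{w_\eta:\eta<\delta\}$.

The second statement is approachability at cofinality $\omega_1$, a consequence of $\square_\mu$. If $0^\#$ does not exist, Jensen's covering lemma gives both the first statement and $\square_\mu$ for all such $\mu$ (see [Je], [Ei]).

**Theorem A.** *Assume $\mathfrak d=\mathfrak c$. Let $\kappa$ be an infinite cardinal such that $(\mathrm A_\mu)$ holds for all cardinals $\mu$ of cofinality $\omega$ with $\mathfrak c<\mu\le\kappa$. Then $\mathbb M_\kappa$ forces that there is a strong P-point. In particular, under $\mathfrak d=\mathfrak c$ this conclusion holds*

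* *for every $\kappa<\mathfrak c^{+\omega}$, with no further hypothesis;*
* *for every $\kappa$, if $0^\#$ does not exist.*

**Theorem B.** *Assume GCH, and suppose that there is a supercompact cardinal with infinitely many measurable cardinals above it. Then there is a forcing extension satisfying GCH in which, for every $\kappa\ge\aleph_\omega$, the algebra $\mathbb M_\kappa$ forces that there are no P-points.*

Theorem A upgrades the P-measure that [BS] obtains under CH to a strong P-point, for any number of random reals, under a hypothesis whose failure requires large cardinals. Theorem B shows that this hypothesis cannot be dropped and that the bound in [DG] is sharp.

Together they show that **(C) is independent of ZFC + GCH**, relative to large cardinals, and that its failure implies that $0^\#$ exists. I do not claim that the large cardinal assumption in Theorem B is optimal.

Theorem A is proved in Section 2 and Theorem B in Sections 3–5.

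### Conventions

We identify $\mathbb M_\kappa$-names for reals with random variables on $2^\kappa$. We use the following consequence of the Borel–Cantelli lemma.

**Fact 1.1.** If $x$ is a random element of $\omega^\omega$, there is a ground model $g\in\omega^\omega$, depending only on the distribution of $x$, such that $\Vdash x\le^*g$.

Indeed, choose $g(n)$ so that $\Pr(x(n)>g(n))\le2^{-n}$.

## 2. Proof of Theorem A

### 2.1. Pathways

A *Turing ideal* is a nonempty subset of $\omega^\omega$ closed under finite joins and Turing reducibility. By a *pathway* we mean an increasing sequence $(A_\alpha)_{\alpha<\theta}$ of Turing ideals, with $\theta$ regular and uncountable, whose union is $\omega^\omega$ and none of whose terms is a dominating family.

This is a variant of the notion from which Cohen [Co] constructed a P-point. Dow and Guzmán [DG] obtain strong P-points from a related notion.

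**Lemma 2.1.** *If there is a pathway, there is a strong P-point.*

*Proof.* Choose strictly increasing positive functions $f_\alpha$ with $f_\alpha\not\le^*h$ for all $h\in A_\alpha$. Passing to a cofinal subsequence, assume $f_\alpha\in A_{\alpha+1}$. Code each nonempty compact subset of $\mathcal P(\omega)=2^\omega$ by its tree of initial segments. Call a family of subsets of $\omega$ *centered* if its finite intersections are infinite.

We construct an increasing sequence $(\mathfrak K_\alpha)_{\alpha<\theta}$. Each $\mathfrak K_\alpha$ will be a family of nonempty compact sets coded in $A_\alpha$, maximal subject to $\bigcup\mathfrak K_\alpha$ being centered. At $0$ and at limits, extend the union of the earlier families by Zorn's lemma.

Given $\mathfrak K_\alpha$, put $I_0=[0,f_\alpha(0))$ and $I_{n+1}=[f_\alpha(n),f_\alpha(n+1))$. For each sequence $\vec{\mathcal C}=(\mathcal C_n)$ of members of $\mathfrak K_\alpha$ which is coded, as a sequence, in $A_\alpha$, let
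$$\mathcal D(\vec{\mathcal C})=\Big\{\bigcup_n(Y_0\cap\dots\cap Y_n\cap I_n):\ (Y_n)\in\prod_n\mathcal C_n\Big\}.$$
This set is compact. Its tree is computable from $\vec{\mathcal C}$ and $f_\alpha$, so it is coded in $A_{\alpha+1}$. The member determined by $(Y_n)$ contains $Y_0\cap\dots\cap Y_n\cap[0,f_\alpha(n))$ for every $n$.

We claim that adding all the sets $\mathcal D(\vec{\mathcal C})$ to $\mathfrak K_\alpha$ keeps the union centered. For $j<m$, take $X_j\in\mathcal K_j\in\mathfrak K_\alpha$ and $D_j\in\mathcal D(\vec{\mathcal C}^j)$. By compactness, for each $n$ there is a least $h(n)$ such that $[n,h(n))$ meets every set
$$\bigcap_{j<m}(X'_j\cap Y^j_0\cap\dots\cap Y^j_n),\qquad X'_j\in\mathcal K_j,\quad Y^j_i\in\mathcal C^j_i.$$
The function $h$ is computable from the codes, so $h\in A_\alpha$. For each of the infinitely many $n$ with $f_\alpha(n)>h(n)$, the set $\bigcap_{j<m}(X_j\cap D_j)$ has an element $\ge n$. This proves the claim. Extend the enlarged family to a maximal $\mathfrak K_{\alpha+1}$.

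Let $\mathcal U=\bigcup_\alpha\bigcup\mathfrak K_\alpha$, a centered family. If $X\subseteq\omega$ is coded in $A_\alpha$, then $\{X\}$ or $\{\omega\setminus X\}$ belongs to $\mathfrak K_\alpha$ by maximality. Hence $\mathcal U$ is an ultrafilter.

Any sequence $\vec{\mathcal C}$ of nonempty compact subsets of $\mathcal U$ is coded in some $A_\alpha$. By maximality its terms belong to $\mathfrak K_\alpha$. Thus $\mathcal D(\vec{\mathcal C})\subseteq\mathcal U$, and the partition used at stage $\alpha$ is as required. ∎

### 2.2. Overlaps of countable sets

Call a set $X$ *tame* if one can assign to each countable $a\subseteq X$ an injection $e_a:a\to\omega$ and a *type* $\operatorname{tp}(a)\in H(\omega_1)$ so that, for all $u,v$, the set
$$\{e_b\circ e_a^{-1}:\ \operatorname{tp}(a)=u,\ \operatorname{tp}(b)=v\}$$
is countable. Here $e_b\circ e_a^{-1}$ is a partial function with domain $e_a[a\cap b]$.

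Tameness depends only on $|X|$. Sets of size at most $\mathfrak c$ are tame, since for them $\operatorname{tp}$ can be taken injective.

**Lemma 2.2.** *Let $(X_j)_{j\in J}$ be tame subsets of $X$. Suppose that each countable $a\subseteq X$ is assigned a countable $R(a)\subseteq J$, and that for all countable $a,b\subseteq X$ there is $j\in R(a)\cap R(b)$ with $a\cap b\subseteq X_j$. Then $X$ is tame.*

*Proof.* Let $e^j,\operatorname{tp}^j$ witness that $X_j$ is tame. Choose the $e_a$ arbitrarily, and put
$$\sigma_{a,j}=e_a\circ(e^j_{a\cap X_j})^{-1},\qquad \operatorname{tp}(a)=\{(\operatorname{tp}^j(a\cap X_j),\sigma_{a,j}):j\in R(a)\}.$$
If $j\in R(a)\cap R(b)$ and $a\cap b\subseteq X_j$, then
$$e_b\circ e_a^{-1}=\sigma_{b,j}\circ\big(e^j_{b\cap X_j}\circ(e^j_{a\cap X_j})^{-1}\big)\circ\sigma_{a,j}^{-1}.\tag{1}$$

To bound the number of possible middle factors independently of $j$, we keep track of a little more. Define countable sets $\Pi(u,v)$ of partial functions on $\omega$, by recursion on the rank of $u\in H(\omega_1)$, as follows.

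* If $u=(0,x)$ and $v=(0,y)$, where $x,y$ are injective partial functions from $\omega$ to $2^\omega$, then $\Pi(u,v)=\{y^{-1}\circ x\}$.
* If $u=(1,U)$ and $v=(1,W)$, then $\Pi(u,v)$ consists of all $\sigma'\circ\pi\circ\sigma^{-1}$, where $(u',\sigma)\in U$, $(v',\sigma')\in W$, $\pi\in\Pi(u',v')$, and $\sigma,\sigma'$ are partial injections on $\omega$.
* Otherwise $\Pi(u,v)=\emptyset$.

**Throughout this section, including the statement of this lemma, we require witnesses to tameness to satisfy**
$$e_b\circ e_a^{-1}\in\Pi(\operatorname{tp}(a),\operatorname{tp}(b)).\tag{2}$$
Sets of size at most $\mathfrak c$ have such witnesses: identify $X$ with a subset of $2^\omega$ and use the type $(0,e_a^{-1})$. In the present situation, the witnesses for the $X_j$ satisfy (2). Replace the type defined above by $(1,\operatorname{tp}(a))$. Then (1) gives (2) for $X$. ∎

The singular case of the next lemma uses a version of a Jensen matrix; compare [FM] and [FS].

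**Lemma 2.3.** *If $(\mathrm A_\mu)$ holds for all $\mu\in(\mathfrak c,\kappa]$ of cofinality $\omega$, then $\kappa$ is tame.*

*Proof.* We argue by induction. Let $\mathfrak c<\mu\le\kappa$ be a cardinal, and assume that all sets of size less than $\mu$ are tame.

Suppose first that $\operatorname{cf}\mu>\omega$. For countable $b\subseteq\mu$, let $\rho(b)$ be the least $\delta<\mu$ with $b\subseteq\delta$. For countable $a$, the set $R(a)=\{\rho(b):b\subseteq a\}$ is countable, and $\rho(a\cap b)\in R(a)\cap R(b)$. Apply Lemma 2.2 with $X_\delta=\delta$.

Now suppose that $\mu=\sup_n\mu_n$, where $\omega_1\le\mu_0<\mu_1<\dots$ are cardinals. A *row* is a $\subseteq$-increasing sequence $K=(K_n)$ of subsets of $\mu$ with $|K_n|\le\mu_n$. Write $K\le^*L$ if $K_n\subseteq L_n$ for almost all $n$. Any family of at most $\mu$ rows has an upper bound: write it as an increasing union of families $\mathcal F_n$ with $|\mathcal F_n|\le\mu_n$, and let $L_n=\bigcup_{K\in\mathcal F_n}K_n$.

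Take $s_\xi,w_\eta,E$ from $(\mathrm A_\mu)$. Define a $\le^*$-increasing sequence of rows $(K^\xi)_{\xi<\mu^+}$, starting with any row.

* Let $K^{\xi+1}$ bound $K^\xi$, the constant row $s_\xi$, and all rows $(\bigcup_{\beta\in w_\eta}K_n^\beta)_n$ with $\eta\le\xi$ and $w_\eta\subseteq\xi$.
* Call a limit $\delta$ *good* if there are $m<\omega$ and a cofinal $B\subseteq\delta$ of order type $\omega_1$ such that $(K^\beta_n)_{\beta\in B}$ is $\subseteq$-increasing for every $n\ge m$. In this case fix such a $B$ and put $K_n^\delta=\bigcup_{\beta\in B}K_n^\beta$. At other limits take any upper bound.

*Every $\delta\in E$ of cofinality $\omega_1$ is good.* Let $A\subseteq\delta$ be the cofinal set given by $(\mathrm A_\mu)$. By the successor clause, for each $\gamma\in A$ there are $\gamma'\in A$ above $\gamma$ and $m(\gamma)<\omega$ such that
$$K_n^\beta\subseteq K_n^{\gamma'}\quad\text{for all }\beta\in A\cap\gamma\text{ and }n\ge m(\gamma).$$
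Choose an uncountable $A'\subseteq A$ on which $m(\gamma)$ is constant and such that $\gamma_1'<\gamma_2$ whenever $\gamma_1<\gamma_2$ are in $A'$. Then $B=\{\gamma':\gamma\in A'\}$ shows that $\delta$ is good.

Let $\mathcal J_\xi$ consist of the countable sets contained in some $K_n^\xi$. These families increase, and their union is $[\mu]^{\le\omega}$. For good $\delta$ we have $\mathcal J_\delta=\bigcup_{\xi<\delta}\mathcal J_\xi$. Put
$$\rho(b)=\min\{\xi\in E:b\in\mathcal J_\xi\},\qquad R_0(a)=\{\rho(b):b\subseteq a\}.$$

*For countable $a$, the set $R_0(a)$ is countable.* Otherwise let $\delta$ be the supremum of its first $\omega_1$ elements. Then $\delta\in E$ and $\delta$ is good. So the countably many sets $a\cap K_n^\delta$ all belong to a single $\mathcal J_\xi$ with $\xi\in E\cap\delta$. Every $b\subseteq a$ with $\rho(b)<\delta$ is contained in one of these sets, and hence has $\rho(b)\le\xi$. This contradicts the choice of $\delta$.

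Since $\rho(a\cap b)\in R_0(a)\cap R_0(b)$, Lemma 2.2 applies to the sets $X_{(\xi,n)}=K_n^\xi$ with $R(a)=R_0(a)\times\omega$. ∎

### 2.3. A pathway in the random extension

As in [Do] and [DG], we exploit the symmetry of the measure algebra.

*Proof of Theorem A.* In $V$, fix $e_a$ and $\operatorname{tp}$ witnessing that $\kappa$ is tame. Let $\theta=\operatorname{cf}\mathfrak c$, and write $H(\omega_1)$ as an increasing union of sets $M_\alpha$, $\alpha<\theta$, each of size less than $\mathfrak c$.

Let $r\in2^\kappa$ be the generic point. For countable $a\subseteq\kappa$ in $V$, define $r_a\in2^\omega$ by $r_a(e_a(\xi))=r(\xi)$ for $\xi\in a$, and $r_a(n)=0$ for $n\notin\operatorname{ran}e_a$. In the extension, let $A_\alpha$ be the Turing ideal generated by the reals $\Phi(r_a)$, where $\operatorname{tp}(a)\in M_\alpha$ and $\Phi:2^\omega\to\omega^\omega$ is a Borel function with a code in $M_\alpha$. Every real of the extension is a ground model Borel function of countably many coordinates of $r$, so $\bigcup_\alpha A_\alpha=\omega^\omega$.

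Fix $\alpha$. Every member of $A_\alpha$ is the value of a random variable
$$\Gamma\big(\Phi_1(r_{a_1}),\dots,\Phi_m(r_{a_m})\big),$$
where the $\Phi_i$ and $a_i$ are as above and $\Gamma$ is a Turing functional. (Let the value be the zero function if the computation is not total.)

The distribution of this variable is determined by $\Gamma$, the functions $\Phi_i$, and the maps $e_{a_j}\circ e_{a_i}^{-1}$ for $1\le i,j\le m$. By tameness, at most $|M_\alpha|+\aleph_0<\mathfrak d$ distributions occur. Fact 1.1 gives in $V$ a family of fewer than $\mathfrak d$ functions such that each member of $A_\alpha$ is $\le^*$ one of them. Choose $f_\alpha\in V$ which is not $\le^*$ any function in this family. Then $f_\alpha\not\le^*h$ for all $h\in A_\alpha$.

Thus $(A_\alpha)_{\alpha<\theta}$ is a pathway, and Lemma 2.1 applies. ∎

## 3. A partition property that excludes P-points

Fix a partition of $\omega$ into infinite sets $C_i$, $i<\omega$. Let $f\in\omega^\omega$. Two $\omega$-sequences $x,y$ are *$f$-close* if there are $z_0<z_1<\dots$ such that, for every $i$,

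* $z_i\in C_i$ and $z_i\ge f(i)$;
* $x(z_i)\ne y(z_i)$;
* $x(n)=y(n)$ for all $n\in C_i$ with $z_i<n<z_{i+1}$.

Consider the following statement, in which the maximum is taken pointwise.

> $(\star_\kappa)$ For every $c:\kappa^\omega\to\omega^\omega$ there are $x,y\in\kappa^\omega$ which are $\max(c(x),c(y))$-close.

The next proof combines a parity argument, in the spirit of [CG], with the Borel–Cantelli method of [Ku].

**Proposition 3.1.** *If $\kappa$ is infinite and $(\star_\kappa)$ holds, then for every $\kappa'\ge\kappa$ the algebra $\mathbb M_{\kappa'}$ forces that there are no P-points.*

*Proof.* Otherwise, by homogeneity, there is a name $\dot{\mathcal U}$ which the trivial condition forces to be a P-point.

Let $G_i=(\mathbb Z/2)^i$. For all $i$, $n\in C_i$ and $\xi<\kappa$, choose a block of $i$ coordinates of $\kappa'$, with all blocks pairwise disjoint. These give independent random variables $r_{n,\xi}$, where $r_{n,\xi}$ is uniform on $G_i$ for $n\in C_i$. Let $\Sigma_m$ be the $\sigma$-algebra generated by all coordinates other than those in the blocks $(n,\xi)$ with $n\ge m$. The $\Sigma_m$ increase, and together they generate the product $\sigma$-algebra.

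For $x\in\kappa^\omega$ in the ground model, put
$$S_k^i(x)=\sum_{n\in C_i,\ n<k}r_{n,x(n)}\in G_i.$$
Since $G_i$ is finite, there is a $G_i$-valued random variable $t^i(x)$ such that
$$\Vdash E_i(x):=\{k:S_k^i(x)=t^i(x)\}\in\dot{\mathcal U}.$$

In the ground model we choose $c(x)\in\omega^\omega$ with two properties.

**(a)** It is forced that $W_x:=\{k:\forall i\ (c(x)(i)\le k\Rightarrow k\in E_i(x))\}$ belongs to $\dot{\mathcal U}$.

**(b)** For each $i$ there is a $\Sigma_{c(x)(i)}$-measurable $G_i$-valued variable $u^i(x)$ with $\Pr(u^i(x)\ne t^i(x))\le2^{-i}$.

Both properties persist when $c(x)$ is increased, so they can be arranged separately. Property (b) can be arranged because $\bigcup_m\Sigma_m$ is metrically dense in the measure algebra.

For (a), take names $\dot W,\dot g$ such that it is forced that $\dot W\in\dot{\mathcal U}$ and $\dot W\setminus\dot g(i)\subseteq E_i(x)$ for all $i$. By Fact 1.1, choose $c(x)$ with $\Vdash\dot g\le^*c(x)$. Then $W_x$ contains the intersection of $\dot W$ with the finitely many $E_i(x)$ for which $\dot g(i)>c(x)(i)$. This gives (a).

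Apply $(\star_\kappa)$ to $c$, obtaining $x,y$ and $(z_i)$. For $z_i<k\le z_{i+1}$ we have
$$S_k^i(x)-S_k^i(y)=\Delta_i:=\sum_{n\in C_i,\ n\le z_i}\big(r_{n,x(n)}-r_{n,y(n)}\big).$$
Since $x(z_i)\ne y(z_i)$, the summand with $n=z_i$ is uniform on $G_i$ and independent of $\Sigma_{z_i}$. The other summands are $\Sigma_{z_i}$-measurable. So are $u^i(x)$ and $u^i(y)$, because $z_i\ge c(x)(i),c(y)(i)$. Hence $\Pr(\Delta_i=u^i(x)-u^i(y))=2^{-i}$, and
$$\Pr\big(\Delta_i=t^i(x)-t^i(y)\big)\le3\cdot2^{-i}.$$
By Borel–Cantelli, it is forced that $\Delta_i=t^i(x)-t^i(y)$ for only finitely many $i$.

But this equality holds whenever $W_x\cap W_y$ meets $(z_i,z_{i+1}]$. So $W_x\cap W_y$ is forced to be finite, contradicting (a). ∎

## 4. A tree forcing which adds no reals

Let $\rho<\mu$ be infinite cardinals. A *$\rho$-selector on $\mu$* is a nonempty poset $R$, together with an assignment $a\mapsto[a]$ of infinite subsets of $\mu$ to its elements, such that:

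* (S1) if $b\le a$, then $[b]\subseteq[a]$;
* (S2) every decreasing sequence in $R$ of length less than $\rho^+$ has a lower bound;
* (S3) for all $a\in R$ and $S\subseteq\mu$ there is $b\le a$ with $[b]\subseteq S$ or $[b]\cap S=\emptyset$.

Applying (S3) $\rho$ times, with (S2) at limits, gives:

* (S4) every function on $[a]$ with at most $2^\rho$ values is constant on $[b]$ for some $b\le a$.

**Proposition 4.1.** *Let $\rho_0<\rho_1<\dots$ be infinite cardinals, let $R_n$ be a $\rho_n$-selector on $\rho_{n+1}$ for each $n$, and let $\tau:\prod_n\rho_{n+1}\to\rho_0$. There are a fiber $F$ of $\tau$ and a poset $\mathbb P$ such that:*

1. *$\mathbb P$ adds no reals;*
2. *$\mathbb P$ adds a sequence $q\in\prod_n\rho_{n+1}$ such that for every $f\in\omega^\omega$ some $y\in F$ is $f$-close to $q$.*

*If the given objects belong to $V_\lambda$ with $\lambda$ inaccessible, then so does $\mathbb P$.*

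The rest of this section is the proof. The poset combines features of diagonal Prikry forcing and Grigorieff forcing. Products of the $R_n$ are ordered coordinatewise.

### The fiber

There are $a^0\in\prod_nR_n$ and a fiber $F$ which meets $\prod_n[a_n]$ for every $a\le a^0$. Otherwise we could use (S2) to avoid the at most $\rho_0$ fibers one after another. This would give a nonempty product $\prod_n[a_n]$ disjoint from every fiber.

Replacing each $R_n$ by its part below $a_n^0$, we may assume
$$F\cap\prod_n[a_n]\ne\emptyset\quad\text{for all }a\in\prod_nR_n.\tag{3}$$

### The poset

A condition is a triple $p=(Z_p,T_p,a^p)$ such that:

* $Z_p\subseteq\omega$, and $Z_p\cap C_i$ is finite for each $i$;
* $a^p\in\prod_{n\notin Z_p}R_n$;
* $T_p$ is a nonempty tree of finite sequences $t$ with $t(n)<\rho_{n+1}$;
* for $t\in T_p$ of length $n$, the set $\{\xi:t^\frown\xi\in T_p\}$ is a singleton if $n\in Z_p$, and equals $[a_n^p]$ if $n\notin Z_p$.

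The singleton is allowed to depend on $t$. Note that level $l$ of $T_p$ has at most $\rho_l$ nodes.

Put $p'\le p$ if $T_{p'}\subseteq T_p$ (which implies $Z_{p'}\supseteq Z_p$) and $a_n^{p'}\le a_n^p$ for all $n\notin Z_{p'}$. Let $D_i=C_0\cup\dots\cup C_i$. Write $p'\le_ip$ if $p'\le p$ and $Z_{p'}\cap D_i=Z_p\cap D_i$.

We use two ways of extending a condition $p$.

* For $s\in T_p$, the condition $p_s$ keeps the nodes comparable with $s$. Its first component is $Z_p\cup\{0,\dots,|s|-1\}$, and its last component is the restriction of $a^p$. For each $l$, the conditions $p_s$ with $|s|=l$ are predense below $p$.
* If $b_n\le a_n^p$ for all $n\notin Z_p$, the condition $p[b]$ has first component $Z_p$ and last component $(b_n)_{n\notin Z_p}$. It keeps the nodes $t$ with $t(n)\in[b_n]$ for all $n<|t|$ outside $Z_p$.

**Lemma 4.2.** *If $p^{i+1}\le_ip^i$ for all $i<\omega$, then the $p^i$ have a common extension.*

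*Proof.* Let $Z=\bigcup_iZ_{p^i}$. Then $Z\cap C_i=Z_{p^i}\cap C_i$ is finite. For $n\notin Z$, choose $b_n$ below all $a_n^{p^i}$. Let $T$ consist of those $t\in\bigcap_iT_{p^i}$ with $t(n)\in[b_n]$ for all $n<|t|$ outside $Z$.

Consider $t\in T$ of length $n$. If $n\notin Z$, its successor set in $T$ is $[b_n]$. If $n\in Z$, its successor sets in the trees $T_{p^i}$ decrease and are eventually one fixed singleton. Thus $(Z,T,b)$ is a condition below every $p^i$. ∎

**Lemma 4.3.** *If $\chi$ is a function on $T_p$ with at most $2^{\rho_0}$ values, there is $b\le a^p$ such that $\chi$ is constant on each level of $T_{p[b]}$.*

*Proof.* By countable closure it suffices to treat one level $l$. Its nodes correspond bijectively to the elements of the finite product $\prod_{n<l,\,n\notin Z_p}[a_n^p]$. We make the colouring constant by induction on the number of factors.

Let $n$ be the largest index. Each $\xi\in[a_n^p]$ induces a colouring of the product of the remaining factors. There are at most $(2^{\rho_0})^{\rho_n}=2^{\rho_n}$ such colourings. By (S4), there is $b_n\le a_n^p$ such that all $\xi\in[b_n]$ induce the same one. Apply the induction hypothesis to it. ∎

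**Lemma 4.4.** *For every condition $p$, every $i$, and every sentence $\varphi$ of the forcing language, some $p'\le_ip$ decides $\varphi$.*

*Proof.* Write $Z=Z_p$. Let $b\le a^p$ in $\prod_{n\notin Z}R_n$, and let $s\in T_p$. A *$b$-witness for $s$* is a condition $v\le p$ deciding $\varphi$ such that:

* $s\in T_v$, and every node of $T_v$ is comparable with $s$;
* every element of $Z_v\cap D_i$ is less than $|s|$;
* $b_n\le a_n^v$ for all $n\notin Z_v$.

The first clause implies that $Z_v$ contains all $n<|s|$. So being a $b$-witness depends only on the $b_n$ with $n\ge|s|$. It also persists when $b$ is decreased.

We first find $b^*\le a^p$ such that
$$\text{if }s\text{ has a }b\text{-witness for some }b\le b^*,\text{ then }s\text{ has a }b^*\text{-witness}.\tag{4}$$
Start with $a^p$ and treat the levels $l=0,1,\dots$ in order. At level $l$, go through its at most $\rho_l$ nodes $s$. If $s$ has a $b$-witness for some $b$ below the current sequence, replace the current coordinates $n\ge l$ by those of $b$. At limit steps, and at the end of the level, take lower bounds. This is possible because only coordinates $n\ge l$ change, and for these $\rho_n\ge\rho_l$. Coordinate $n$ does not change after level $n$, so we obtain a final sequence $b^*$. It satisfies (4) by the two observations above.

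For each $s$ which has a $b^*$-witness, choose one, $v(s)$. Let $\chi(s)$ be the pair consisting of $Z_{v(s)}$ and the truth value which $v(s)$ gives to $\varphi$. For all other $s$, let $\chi(s)=*$. Lemma 4.3, applied to $p[b^*]$, gives $b\le b^*$ such that $\chi$ is constant on each level of $T_{p[b]}$.

Take $v\le p[b]$ deciding $\varphi$. Choose $l$ above the finite set $Z_v\cap D_i$, and choose $s_0\in T_v$ of length $l$. Define $b'\le b$ by $b'_n=a_n^v$ for $n\notin Z_v$, and $b'_n=b_n$ for $n\in Z_v\setminus Z$. Then $v_{s_0}$ is a $b'$-witness for $s_0$. By (4), $\chi(s_0)\ne*$.

Let $L$ be level $l$ of $T_{p[b]}$. It follows that $v(s)$ is defined for every $s\in L$. Moreover, all these conditions have the same first component $Z^*\supseteq Z$ and decide $\varphi$ in the same way. Put
$$Z'=Z\cup\{n\in Z^*:n\ge l\},\qquad T'=\bigcup_{s\in L}T_{v(s)[b]}.$$
Up to level $l$, the tree $T'$ agrees with $T_{p[b]}$. Above $s\in L$, it agrees with $T_{v(s)[b]}$. Hence $p'=(Z',T',(b_n)_{n\notin Z'})$ is a condition extending $p$.

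All elements of $Z^*\cap D_i$ are less than $l$, so $p'\le_ip$. Finally, $p'_s=v(s)[b]\le v(s)$ for each $s\in L$. These conditions are predense below $p'$, so $p'$ decides $\varphi$. ∎

### Proof of Proposition 4.1

Given a condition and a name $\dot X$ for a subset of $\omega$, use Lemma 4.4 to build below that condition a sequence $p^{i+1}\le_ip^i$ in which $p^{i+1}$ decides "$i\in\dot X$". By Lemma 4.2, some condition decides all of $\dot X$. This proves clause 1.

By density of the conditions $p_s$, a generic filter determines a unique sequence $q$ which is a branch through the trees of all its conditions. Fix $f\in\omega^\omega$, which by clause 1 lies in the ground model, and fix a condition $p$. By (3), there is $y\in F$ with $y(n)\in[a_n^p]$ for all $n\notin Z_p$.

Choose $z_0<z_1<\dots$ with $z_i\in C_i$, $z_i\ge f(i)$, and $z_i$ above all elements of $Z_p\cap C_i$. Let
$$N=\bigcup_i\big(C_i\cap[z_i,z_{i+1})\big).$$
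This set is disjoint from $Z_p$ and has finite intersection with each $C_i$. For $n\in N$, choose $w(n)\in[a_n^p]$ so that $w(n)\ne y(n)$ if $n$ is one of the $z_i$, and $w(n)=y(n)$ otherwise.

Keep only those nodes of $T_p$ which agree with $w$ wherever both are defined. This gives an extension of $p$ with first component $Z_p\cup N$. It forces that $q$ and $y$ are $f$-close. Clause 2 follows by density.

The last assertion of the proposition is clear from the definition of $\mathbb P$. ∎

## 5. Proof of Theorem B

### 5.1. Obtaining selectors

The following lemma is a form of a classical observation due to Laver and to Galvin, Jech and Magidor [GJM].

**Lemma 5.1.** *If $\mu$ is measurable and $\omega\le\rho<\mu$, then $\operatorname{Col}(\rho^+,{<}\mu)$ forces that there is a $\rho$-selector on $\mu$.*

*Proof.* Let $U$ be a normal measure on $\mu$ and let $G$ be generic. Let $R$ consist of the ground model functions $h$ with $\operatorname{dom}h\in U$ and $h(\alpha)\in\operatorname{Col}(\rho^+,[\alpha,\mu))$ for all $\alpha\in\operatorname{dom}h$. Put $h'\le h$ if $\operatorname{dom}h'\subseteq\operatorname{dom}h$ and $h'(\alpha)\supseteq h(\alpha)$ for all $\alpha\in\operatorname{dom}h'$. Let
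$$[h]=\{\alpha\in\operatorname{dom}h:h(\alpha)\in G\}.$$
Every condition of the collapse is compatible with $h(\alpha)$ for all large $\alpha\in\operatorname{dom}h$, so $[h]$ is unbounded in $\mu$. Property (S1) is clear. For (S2), a decreasing sequence of length less than $\rho^+$ lies in the ground model, and we may intersect the domains and take unions of the values.

For (S3), fix $h$, a name $\dot S$ and a condition $d$. For each sufficiently large inaccessible $\alpha\in\operatorname{dom}h$, extend $d\cup h(\alpha)$ to a condition deciding "$\alpha\in\dot S$". Write this condition as $d_\alpha\cup h'(\alpha)$, with $d_\alpha\in\operatorname{Col}(\rho^+,{<}\alpha)\subseteq V_\alpha$ and $h'(\alpha)\in\operatorname{Col}(\rho^+,[\alpha,\mu))$.

By normality, on some $B\in U$ the decision is constant and $d_\alpha$ has a constant value $d'$. Then $d'$ extends $d$ and forces that $[h'{\restriction}B]$ is contained in $\dot S$ or disjoint from $\dot S$. Now (S3) follows by density. ∎

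Assume GCH, let $\lambda$ be supercompact, and let $\rho_1<\rho_2<\dots$ be measurable cardinals above $\lambda$. Put $\rho_0=\lambda^+$ and $\kappa=\sup_n\rho_n$.

By Laver's theorem [La], a $\lambda$-c.c. forcing of size $\lambda$ makes the supercompactness of $\lambda$ indestructible under ${<}\lambda$-directed closed forcing. It preserves GCH at and above $\lambda$. By the Lévy–Solovay theorem, forcing of size less than a measurable cardinal preserves its measurability, so each $\rho_{n+1}$ remains measurable.

Next force with the full support iteration of the collapses $\operatorname{Col}(\rho_n^+,{<}\rho_{n+1})$, $n<\omega$. This iteration is ${<}\lambda$-directed closed. The cardinal $\rho_{n+1}$ is still measurable before step $n$, so that step produces a $\rho_n$-selector on $\rho_{n+1}$. The remaining iteration adds no sequences of length $\rho_{n+1}$, and therefore preserves this selector.

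The usual computation for Lévy collapses gives $\rho_{n+1}=\rho_n^{++}$ and GCH on $[\lambda,\kappa)$. No countable sequences are added, so $2^\kappa=\kappa^{\aleph_0}=\kappa^+$. The iteration has size $\kappa^+$, so GCH also holds above $\kappa$.

From now on, $V$ denotes the resulting model. In it:

* $\lambda$ is supercompact and $\kappa=\lambda^{+\omega}$;
* GCH holds at and above $\lambda$, and in particular $2^\lambda=\rho_0$;
* for each $n$ there is a $\rho_n$-selector $R_n$ on $\rho_{n+1}$.

### 5.2. Forcing the partition property

Let $\mathcal N$ be the set of posets in $V_\lambda$ which add no reals. For $\mathbb P\in\mathcal N$, let
$$\mathbb Q_{\mathbb P}=\mathbb P*\dot{\operatorname{Col}}(\omega_1,\lambda).$$
This poset adds no reals. Since $\lambda$ is inaccessible, we may take it to have size $\lambda$.

In the next proof, counterexamples for all small posets are considered at once, and the poset is chosen after reflecting. This device comes from work of Hayut [Ha] and Eskew–Hayut [EH] on Chang's conjecture.

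**Proposition 5.2.** *For some $\mathbb P\in\mathcal N$, some condition of $\mathbb Q_{\mathbb P}$ forces $(\star_\kappa)$.*

*Proof.* Suppose not. For each $\mathbb P\in\mathcal N$, choose a $\mathbb Q_{\mathbb P}$-name $\dot c_{\mathbb P}$ which is forced to be a counterexample to $(\star_\kappa)$. For $y\in\kappa^\omega$, put
$$\tau(y)=\{(\mathbb P,s,g):\ \mathbb P\in\mathcal N,\ s\in\mathbb Q_{\mathbb P},\ g\in\omega^\omega,\ s\Vdash\dot c_{\mathbb P}(\check y)=\check g\}.$$
The values of $\tau$ are subsets of a fixed set of size $\lambda$. Since $2^\lambda=\rho_0$, we may regard $\tau$ as a function into $\rho_0$.

*Claim.* There are $(\bar\rho_n)$, $(\bar R_n)$ and $\bar\tau$ in $V_\lambda$ satisfying the hypotheses of Proposition 4.1, and an injection $\iota:\sup_n\bar\rho_n\to\kappa$, such that
$$\bar\tau(y)=\bar\tau(y')\ \Longrightarrow\ \tau(\iota\circ y)=\tau(\iota\circ y').\tag{5}$$

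To see this, choose a limit ordinal $\vartheta>\kappa$ with $(R_n),\tau\in V_\vartheta$. Let $j:V\to M$ be elementary with critical point $\lambda$, with $j(\lambda)>\vartheta$, and with $M$ closed under $|V_\vartheta|$-sequences. For $y\in\kappa^\omega$ we have $j(y)=j\circ y$, and therefore
$$j(\tau)(j\circ y)=j(\tau(y)).$$
So in $M$, the objects $(\rho_n)$, $(R_n)$, $\tau{\restriction}\prod_n\rho_{n+1}$ and $j{\restriction}\kappa$ witness the claim with $j(\lambda),j(\kappa),j(\tau)$ in place of $\lambda,\kappa,\tau$. The claim follows by elementarity.

Apply Proposition 4.1 to the objects given by the claim. We obtain $\mathbb P\in\mathcal N$ and a fiber $F$ of $\bar\tau$. Let $H$ be $\mathbb Q_{\mathbb P}$-generic, let $q$ be the sequence added by $\mathbb P$, and let $c$ be the interpretation of $\dot c_{\mathbb P}$.

No reals are added, so for each $y\in F$ some condition in $H$ decides the whole value $c(\iota\circ y)$. By (5) and the definition of $\tau$, this value is the same function $g$ for all $y\in F$.

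Let $x=\iota\circ q$ and $f=\max(g,c(x))$. Then $f\in V$, so some $y\in F$ is $f$-close to $q$. Since $\iota$ is injective, $\iota\circ y$ is $f$-close to $x$. But $f=\max(c(\iota\circ y),c(x))$. This contradicts the assumption that $c$ is a counterexample to $(\star_\kappa)$. ∎

### 5.3. The final model

Force with $\mathbb Q_{\mathbb P}$ below a condition given by Proposition 5.2, and call the extension $W$.

This forcing adds no reals, collapses $\lambda$ to $\omega_1$, and has size $\lambda$. Consequently CH holds in $W$, all cardinals above $\lambda$ are preserved, and $\kappa=\aleph_\omega^W$. Since GCH held at and above $\lambda$, counting names shows that $W$ satisfies GCH.

Finally, $(\star_{\aleph_\omega})$ holds in $W$. By Proposition 3.1, adding at least $\aleph_\omega$ random reals to $W$ gives a model with no P-points. This proves Theorem B. ∎

Combining Theorems A and B with [BS] describes all the extensions of $W$ by the algebras $\mathbb M_\nu$.

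**Corollary 5.3.** *Over the GCH model $W$, the algebra $\mathbb M_\nu$ forces that there is a strong P-point if $\nu<\aleph_\omega$. If $\nu\ge\aleph_\omega$, it forces that there is a P-measure but no P-point.*
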